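\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand\Q{\mathbf{Q}}
\newcommand\Z{\mathbf{Z}}
\newcommand\N{\mathbf{N}}
\newcommand\R{\mathbf{R}}
\newcommand\PP{\mathbf{P}}
\newcommand\Kbar{\overline{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cL{\mathcal{L}}
\newcommand\cK{\mathcal{K}}
\newcommand\cH{\mathcal{H}}
\newcommand\hh{\widehat{h}}
\newcommand\Frob{\mathrm{Frob}}
\newcommand\vol{\operatorname{vol}}

\newtheorem{maintheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title{Small points of endomorphisms with inseparable reduction}
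\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the dynamical Bogomolov problem for polarized endomorphisms $f$ whose reduction at one prime factors through Frobenius, in arbitrary dimension and codimension. We prove that if a subvariety $V$ has a dense set of points of arbitrarily small canonical height, then no nonconstant function on $V$ factors through all the iterates of $f$. On an abelian variety, this is the statement that $V$ is a translate of an abelian subvariety. We also prove a uniform Bogomolov theorem for subvarieties whose iterates are of general type, with bounds which are polynomial in the degree and independent of the field of definition. When the iterates of $f$ are birational on $V$, our bounds are optimal up to a power of a logarithm.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $K$ be a number field and let $X$ be a geometrically integral projective variety over $K$. An endomorphism $f$ of $X$ is polarized if $f^*\cL\simeq\cL^{d}$ for an ample line bundle $\cL$ and an integer $d\geq2$. It then has a canonical height $\hh$, which vanishes exactly at the preperiodic points. By a subvariety we mean an irreducible closed subset $V$ of $X_{\Kbar}$. Its essential minimum $\mu(V)$ is the infimum of those $\theta$ for which the points of height $\hh\leq\theta$ are Zariski dense in $V$.

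The dynamical Bogomolov problem asks for a description of the subvarieties with $\mu(V)=0$, and for lower bounds on $\mu(V)$ for the others. It contains the dynamical Manin--Mumford problem, which concerns subvarieties with a dense set of preperiodic points. Zhang \cite{Zha95,Zha06} conjectured that $\mu(V)=0$ only if $V$ is preperiodic. Ghioca, Tucker and Zhang \cite{GTZ11} found counterexamples, which are elliptic curves in a product of elliptic curves with complex multiplication.

The model is the theorem of Ullmo \cite{Ull98} and Zhang \cite{Zha98} on abelian varieties. Its substance is geometric: if $\mu(V)=0$, then $V$ is a translate of an abelian subvariety. In particular, a subvariety of general type has few small points. This was made effective and uniform in $V$ by David and Philippon \cite{DP02}. Bounds which are optimal up to logarithms were obtained for tori by Amoroso and David \cite{AD03} and by Amoroso and Viada \cite{AV09}. Galateau \cite{Gal10a,Gal10b} obtained such bounds for abelian varieties, in small codimension or under a conjecture of Serre on ordinary primes.

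Much less is known without a group law. Split maps of $(\PP^1)^n$ were treated by Ghioca, Nguyen and Ye \cite{GNY18}, and most regular polynomial maps of the plane by Dujardin, Favre and Ruggiero \cite{DFR}. For recent quantitative and uniform results, see the work of Mavraki and Yap \cite{MY25}, of Ji and Yap \cite{JY26}, and of Gauthier and Taflin \cite{GT26}. On the $p$-adic side, Xie \cite{Xie18} proved the Manin--Mumford statement for the periodic points of lifts of Frobenius on $\PP^N$ (see also \cite{Pen20}), and Mello \cite{Mel26} gave lower bounds for the height of a point under a polynomial of Frobenius type.

In this paper, we prove the geometric statement and its uniform versions for subvarieties of any dimension, under a condition on $f$ at a single prime. Let $v$ be a place of $K$ above a prime $p$, let $R\subset K$ be its valuation ring, and let $\pi$ be a uniformizer of $R$.

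\begin{defi*}
We say that $f$ has \emph{inseparable reduction} at $v$ if $(X,f,\cL)$ extends to a polarized endomorphism of a flat projective $R$-scheme $\cX$, and if the induced endomorphism of the special fibre is of the form $g\circ\Frob$, where $\Frob$ is the absolute Frobenius and $g$ is a morphism of schemes.
\end{defi*}

For example, this holds for the endomorphism of $\PP^N$ with coordinates
\[
G_i(X_0^p,\ldots,X_N^p)+\pi H_i(X_0,\ldots,X_N),\qquad 0\leq i\leq N,
\]
where the $G_i$ and $H_i$ are forms over $R$ of degrees $d/p$ and $d$, and the reductions of the $G_i$ have no common zero over $\overline{\mathbf{F}}_p$. In every degree $d\geq 2$ and for every $p$ dividing $d$, these maps form a nonempty $v$-adically open set. The condition also holds for multiplication by $p$ on an abelian variety with good reduction at $v$.

From now on, we assume that $f$ has inseparable reduction at $v$. We fix a projective embedding of $X$ as in \S1.1 (the identity if $X=\PP^N$ is as above), and we use it to measure degrees and heights. We write $V_n=f^n(V)$. The maps $f^n$ give a decreasing chain of function fields
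\[
\Kbar(V)\supset\Kbar(V_1)\supset\Kbar(V_2)\supset\cdots,
\]
and we say that $V$ is \emph{exact} if the intersection of this chain is $\Kbar$. For multiplication by $p$ on an abelian variety, the exact subvarieties are the translates of abelian subvarieties (Proposition \ref{prop abelian}). The following result therefore extends the theorem of Ullmo and Zhang.

\begin{maintheo}\label{theo exact}
If $V$ is a subvariety with $\mu(V)=0$, then $V$ is exact. In particular, a subvariety with a Zariski dense set of preperiodic points is exact.
\end{maintheo}

In the next two statements, $\kappa$ depends only on the model of $(X,f,\cL)$ and on the embedding. It depends neither on the height nor on the field of definition of the subvarieties.

\begin{maintheo}\label{theo uniform}
There exists $\kappa>0$ with the following property. Let $\delta\geq2$ and let $V$ be a subvariety of degree at most $\delta$. Then the points of $V$ of height $\hh\leq\delta^{-\kappa}$ lie in a finite union of subvarieties $Y_i\subset V$ such that:
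\begin{enumerate}
\item $\sum_i\deg Y_i\leq\delta^{\kappa}$;
\item for each $i$, either $Y_i$ is a point, or $f^n(Y_i)$ is not of general type for some $n\leq\kappa\log\delta$.
\end{enumerate}
\end{maintheo}

For instance, a curve of degree at most $\delta$ whose iterates all have geometric genus at least $2$ contains at most $\delta^\kappa$ points of height at most $\delta^{-\kappa}$. When the iterates of $f$ are birational on $V$, we find the correct exponents.

\begin{maintheo}\label{theo sharp}
There exists $\kappa>0$ with the following property. Let $\delta\geq3$ and put $M=\delta(\log\delta)^\kappa$. Let $V$ be a subvariety of positive dimension, cut out set-theoretically by forms of degree at most $\delta$, such that $f^n:V\to V_n$ is birational for all $n$. Then the points of $V$ of height $\hh\leq1/M$ lie on a hypersurface of degree at most $M$ which does not contain $V$. In particular,
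\[
\mu(V)\geq\frac{1}{\delta(\log\delta)^{\kappa}},
\]
and if $V$ is a curve of degree at most $\delta$, there are at most $\delta^2(\log\delta)^\kappa$ such points.
\end{maintheo}

The examples of \S5 show that the powers of $\delta$ in Theorem \ref{theo sharp} cannot be improved. They also show that Theorem \ref{theo exact} is false without inseparability, and that ``exact'' cannot be replaced by ``preperiodic''. We do not classify the exact subvarieties of a general $f$, so our results stop short of a complete description of the subvarieties with $\mu(V)=0$.

The idea of the proofs is the following. Modulo $\pi$, the coordinates of $f^n$ are $p^n$-th powers. If the function field of $V_n$ is large, then most functions on $V_n$ are far from being $p^n$-th powers, and it takes large denominators to write them as polynomials in the coordinates. This makes an interpolation determinant on $V_n$ extremely small at $v$. The gain per row is exponential in $n$, whereas small points only cost $O(n)$ per row at the other places.

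The inseparability of multiplication by $p$ is already central to the work of Raynaud \cite{Ray83} and Buium \cite{Bui96} on torsion points. Playing a $p$-adic estimate against a lower bound for a Hilbert function is the strategy of \cite{AV09}, and interpolation determinants are due to Laurent \cite{Lau94}. To control the other places we use forms built out of the iterates of $f$, following Baker \cite{Bak06} and Looper \cite{Loo24}. Our main contribution is the local estimate of \S3, which uses no group law and makes no assumption on the reduction of $V$.

\section*{Structure of the paper}

The first section sets up heights and recalls what we need about Hilbert functions. In \S2, we attach finitely many valuations to a projective variety over a $p$-adic field, and we count sections on their residue fields by means of Okounkov bodies. The determinant is estimated in \S3. In \S4, we apply the product formula and prove the three theorems. Examples are given in \S5.

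\section{Polarized endomorphisms and heights}

\subsection{Models and canonical heights}

After replacing $\cL$ by a power, we may assume that it embeds $\cX$ in $\PP^N_R$ and that $R[X_0,\ldots,X_N]_t\to H^0(\cX,\cL^t)$ is surjective for all $t\geq1$. Then $f$ is given by forms $F=(F_0,\ldots,F_N)$ of degree $d$, with coefficients in $R$ and without common zero on $\cX$. We write $F^n$ for the $n$-th iterate of $F$. The morphism $f$ is finite and surjective.

We write $\|\cdot\|$ for the maximum of the absolute values of the coordinates of a vector, or of the coefficients of a polynomial. Over any valued extension of $(K,v)$, a point $x$ of the affine cone over $X$ satisfies
\begin{equation}\label{eq good}
\|F(x)\|=\|x\|^d.
\end{equation}

If $K'$ is a number field and $w$ is a place of $K'$, we let $|\cdot|_w$ extend the usual absolute value of $\Q$ below $w$, and we put $n_w=[K'_w:\Q_w]/[K':\Q]$. The Weil height on $\PP^N$ is $h(x)=\sum_wn_w\log\|x\|_w$. By \cite{CS93}, the limit $\hh(x)=\lim d^{-n}h(f^n(x))$ exists on $X(\Kbar)$, and there is a constant $c_0$ such that
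\begin{equation}\label{eq height}
\hh\circ f=d\,\hh,\qquad|\hh-h|\leq c_0.
\end{equation}
The constants $c,c_0,c_1,\ldots$ below depend only on the data fixed so far.

\subsection{Forms adapted to the dynamics}

The next lemma is a variant of the constructions of \cite{Bak06} and \cite[\S2.2]{Loo24}. Let $A$ be the homogeneous coordinate ring of $X$.

\begin{lemm}\label{lemm adapted}
There exists $r\geq1$ such that, for all $j\geq1$ and $L_j=r(1+d+\cdots+d^{j-1})$, the space $A_{L_j}$ is spanned by the products
\[
M_0(X)\,M_1(F(X))\cdots M_{j-1}(F^{j-1}(X)),
\]
where the $M_i$ are monomials of degree $r$.
\end{lemm}
\begin{proof}
The $F_i$ have no common zero on $X$, so there exists $r\geq 1$ such that $A_{t+d}=\sum_iA_tF_i$ for all $t\geq r$. Substitution of $F$ is a ring endomorphism $F^*$ of $A$, and induction on $m$ gives $A_{r+dm}=A_r\cdot F^*(A_m)$. Since $L_1=r$ and $L_j=r+dL_{j-1}$, the lemma follows by induction on $j$.
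\end{proof}

We call these products \emph{adapted forms}. Their coefficients lie in $R$.

\subsection{Hilbert functions}

If $W\subset\PP^N$ is a projective variety, we let $H_W(L)$ be the dimension of the space of forms of degree $L$ modulo those which vanish on $W$. The words ``cut out'' are always meant set-theoretically.

\begin{prop}\label{prop hilbert}
Let $W\subset\PP^N$ be an irreducible variety of dimension $e$ over an algebraically closed field of characteristic $0$, cut out by forms of degree at most $\delta'$. If $L\geq2N\delta'$, then
\[
H_W(L)\geq\deg W\cdot\frac{(L/2)^e}{e!}.
\]
\end{prop}
\begin{proof}
Put $s=(N-e)(\delta'-1)$. Chardin and Philippon \cite[Corollaire 3]{CP99} prove that $H_W(L)\geq\deg W\cdot\binom{L-s+e}{e}$ for $L>s$. Here $s\leq L/2$.
\end{proof}

We use the standard fact that a closed subset of $\PP^N$ whose irreducible components have total degree $\Delta$ is cut out by forms of degree at most $\Delta$.

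\begin{lemm}\label{lemm equations}
If a subvariety $V$ is cut out by forms of degree at most $\delta$, then $V_n$ is cut out by forms of degree at most $\delta_n=\deg(X)\,d^{Nn}\delta$.
\end{lemm}
\begin{proof}
Let $y\in\PP^N$ be a point outside $V_n$. If $y\notin X$, an equation of $X$ separates $y$ from $V_n$. If $y\in X$, then $f^{-n}(y)$ is a nonempty finite set disjoint from $V$. Choose a form $G$ of degree $\delta$ which vanishes on $V$ and at no point of this set, and let $Z=X\cap\{G=0\}$. The components of $Z$ have total degree at most $\delta\deg X$, so those of $f^n(Z)$ have total degree at most $\delta_n$. Finally, $f^n(Z)$ contains $V_n$ and does not contain $y$.
\end{proof}

\section{Gauss points and their residue fields}

Let $C$ be the completion of an algebraic closure of $K_v$. Let $\cO_C$ be its ring of integers and let $k$ be its residue field, which is algebraically closed. Absolute values on extensions of $C$ are assumed to extend that of $C$, and a bar denotes a residue class.

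\subsection{Gauss points}

We need the stability theorem of Grauert and Remmert.

\begin{theo}\label{theo stability}
Endow $C(u)=C(u_1,\ldots,u_e)$ with the Gauss norm, and let $E$ be a finite extension of $C(u)$. For every extension $\eta$ of this norm to $E$, the degree of the completion $\widehat E_\eta$ over $\widehat{C(u)}$ is equal to the degree of the residue field extension. The sum of these degrees over all $\eta$ is $[E:C(u)]$.
\end{theo}
\begin{proof}
The field $C(u)$ is defectless, see \cite[\S5.3.2]{BGR84} or \cite[Theorem 1.1]{Kuh10}. Its value group is divisible, so all ramification indices are $1$.
\end{proof}

Let $W\subset\PP^N_C$ be an irreducible variety of dimension $e\geq1$ and degree $\Delta$. The special fibre of its closure in $\PP^N_{\cO_C}$ has dimension $e$. Choose linear forms $\ell_0,\ldots,\ell_e$ over $\cO_C$ without common zero on this special fibre, so that $\|\ell(y)\|=\|y\|$ on the cone over $W(C)$. They define a finite map $W\to\PP^e$ of degree $\Delta$, and we put $u_i=\ell_i/\ell_0$.

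We let $\Sigma(W)$ be the finite set of extensions to $C(W)$ of the Gauss norm of $C(u)$, and we call its elements the \emph{Gauss points} of $W$. For $\eta\in\Sigma(W)$, let $\cK_\eta$ be the residue field and let $\Delta_\eta=[\cK_\eta:k(\bar u)]$. By Theorem \ref{theo stability},
\begin{equation}\label{eq sum}
\sum_{\eta\in\Sigma(W)}\Delta_\eta=\Delta.
\end{equation}
Let $B_L(\eta)$ be the space of sections of $\cO(L)$ on the normalization of $\PP^e_k$ in $\cK_\eta$. We view it as a subspace of $\cK_\eta$ by dividing by $\ell_0^L$. The space $B_1(\eta)$ contains $1,\bar u_1,\ldots,\bar u_e$, and $B_L(\eta)B_{L'}(\eta)\subset B_{L+L'}(\eta)$. Since $\cO(1)$ is ample on the normalization, every element of $\cK_\eta$ is a quotient of two elements of some $B_L(\eta)$, and
\begin{equation}\label{eq asymptotic}
\dim_kB_L(\eta)\sim\Delta_\eta L^e/e!\qquad(L\to\infty).
\end{equation}

For a form $P$ of degree $L$, we put $\|P\|_W=\sup_{y\in W(C)}|P(y)|/\|y\|^L$. Clearly $\|P\|_W\leq\|P\|$.

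\begin{lemm}\label{lemm gauss}\leavevmode
\begin{enumerate}
\item We have $\|P\|_W=\max_{\eta\in\Sigma(W)}|P/\ell_0^L|_\eta$. If $\|P\|_W\leq1$, then the residue of $P/\ell_0^L$ at $\eta$ lies in $B_L(\eta)$.
\item The space of forms of degree $L$ modulo those vanishing on $W$ has an orthonormal basis for $\|\cdot\|_W$.
\item An absolute value on $C(W)$ lies in $\Sigma(W)$ if and only if the corresponding reduction of the generic point of $W$ is a point of $\PP^N_k$ of transcendence degree $e$.
\end{enumerate}
\end{lemm}
\begin{proof}
The homogeneous coordinate ring of $W$ is a domain, finite over the normal graded ring $C[\ell_0,\ldots,\ell_e]$. The characteristic polynomial of $P$ is therefore $Z^\Delta+a_1Z^{\Delta-1}+\cdots+a_\Delta$, where $a_i$ is a form of degree $iL$ in the $\ell_j$. At a point of $C^{e+1}$, its roots are the values of $P$ on the fibre above that point. Hence $\|P\|_W=\max_i\|a_i\|^{1/i}$. This number is also the largest absolute value of a conjugate of $P/\ell_0^L$ over the valued field $C(u)$, which gives the equality in (1). If it is at most $1$, we can reduce the characteristic polynomial, and the second assertion follows by normality.

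For (2), use weak approximation and \eqref{eq sum} to choose $z_1,\ldots,z_\Delta\in C(W)$, integral at every $\eta$, whose residues form a $k(\bar u)$-basis of $\prod_\eta\cK_\eta$. They form an orthonormal $C(u)$-basis of $C(W)$ for the norm $\max_\eta|\cdot|_\eta$. After clearing denominators, a finite dimensional $C$-subspace of $C(W)$ thus embeds isometrically in some $C^s$ with the maximum norm. Every subspace of the latter has an orthonormal basis.

For (3), choose coordinates $x$ of the generic point with $\|x\|=1$ for the given absolute value. By the proof of (1), each $X_i$ satisfies a homogeneous monic equation over $\cO_C[\ell_0,\ldots,\ell_e]$. Hence $\|\ell(x)\|=1$, and the points $\bar x\in\PP^N_k$ and $\overline{\ell(x)}\in\PP^e_k$ have the same transcendence degree. The second one is the generic point of $\PP^e_k$ exactly when the absolute value induces the Gauss norm on $C(u)$.
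\end{proof}

\begin{lemm}\label{lemm pullback}
Let $V\subset X_C$ be irreducible of dimension $e\geq1$ and let $W=f^n(V)$. Every extension to $C(V)$ of a Gauss point of $W$ is a Gauss point of $V$.
\end{lemm}
\begin{proof}
By \eqref{eq good}, the reductions $\bar x$ and $\bar y$ of the two generic points satisfy $\bar y=\bar F^n(\bar x)$. As $\bar y$ has transcendence degree $e$, so does $\bar x$. Now apply Lemma \ref{lemm gauss}(3).
\end{proof}

\subsection{Lifting the subfield of $p^n$-th powers}

\begin{lemm}\label{lemm subfield}
Let $\xi$ be a Gauss point of a variety $V$ of dimension $e$, and let $Q$ be a power of $p$. Let $\cH$ be the completion of $C(V)$ at $\xi$, with ring of integers $\cO$. There is a subfield $\cH_0$ of $\cH$ containing $C$, with residue field $\cK_\xi^Q$, whose ring of integers $\cO_0$ satisfies
\[
z^Q\in\cO_0+p\cO\qquad\text{for all }z\in\cO.
\]
\end{lemm}
\begin{proof}
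Let $t_1,\ldots,t_e\in C(V)$ lift a separating transcendence basis of $\cK_\xi$ over $k$. Then $\xi$ induces the Gauss norm on $C(t^Q)=C(t_1^Q,\ldots,t_e^Q)$. The extension $\cK_\xi^Q/k(\bar t^{\,Q})$ is finite and separable. By Hensel's lemma, it lifts to an unramified extension $\cH_0$ of $\widehat{C(t^Q)}$ inside $\cH$. Theorem \ref{theo stability} gives
\[
[\cH:\cH_0]=[\cK_\xi:\cK_\xi^Q]=Q^e.
\]
The monomials $t^a$ with $0\leq a_i<Q$ reduce to a basis of $\cK_\xi$ over $\cK_\xi^Q$, so they form an orthonormal basis of $\cH$ over $\cH_0$. Any $z\in\cO$ can therefore be written as $\sum_ab_at^a$ with $b_a\in\cO_0$, and then $z^Q\equiv\sum_ab_a^Qt^{Qa}\bmod p\cO$.
\end{proof}

\subsection{Valuations of maximal rank}

Let $\cK$ be a finitely generated extension of $k$ of transcendence degree $e$. We say that a valuation $\nu$ of $\cK$ has \emph{maximal rank} if it is trivial on $k$ and if its value group is isomorphic to $\Z^e$ as a group. Such valuations exist, and the property is preserved by extension and restriction along finite field extensions. By Abhyankar's inequality, the residue field of $\nu$ is $k$. For a subspace $U$, we write $\nu(U)$ for the set of values of its nonzero elements. If $U\subset\cK$ is a finite dimensional $k$-subspace, we then have
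\begin{equation}\label{eq leaves}
\#\nu(U)=\dim_kU.
\end{equation}

\begin{prop}\label{prop okounkov}
Let $\eta\in\Sigma(W)$, and let $\nu$ be a valuation of maximal rank of $\cK_\eta$ with value group $\Lambda$. Let $\Omega\subset\Lambda\otimes\R$ be the closed convex hull of $\bigcup_{L\geq1}\nu(B_L(\eta))/L$. Then $\Omega$ is compact and contains $0$, and its volume is $\Delta_\eta/e!$ when $\Lambda$ has covolume $1$.
\end{prop}
\begin{proof}
Kaveh and Khovanskii \cite[\S1]{KK12} prove the following. Let $S\subset\N\times\Z^e$ be a semigroup which generates the group $\Z^{e+1}$ and whose slices satisfy $\#S_L=O(L^e)$. Then the closed convex hull of $\bigcup_{L\geq1}S_L/L$ is compact, with volume $\lim\#S_L/L^e$.

We apply this with $S_L=\nu(B_L(\eta))$. This semigroup generates $\Z\times\Lambda$, because $1\in B_1(\eta)$ and every element of $\cK_\eta$ is a quotient of two sections. We conclude by \eqref{eq asymptotic} and \eqref{eq leaves}.
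\end{proof}

We deduce that $\nu(B_L(\eta))$ cannot be concentrated in a few cosets of a sublattice. It is important that the bound is not merely asymptotic in $L$.

\begin{lemm}\label{lemm cosets}
Keep this notation. Let $\Lambda'$ be a subgroup of $\Lambda$ containing $Q\Lambda$, and assume that $\nu(B_m(\eta))$ spans $\Lambda\otimes\R$. If $L\geq eQm$, then each coset of $\Lambda'$ contains at most
\[
\frac{\Delta_\eta(2L)^e}{e!\,[\Lambda:\Lambda']}
\]
elements of $\nu(B_L(\eta))$.
\end{lemm}
\begin{proof}
Choose linearly independent $w_1,\ldots,w_e\in\nu(B_m(\eta))$, and let
\[
\Pi=\Bigl\{\sum_is_iQw_i\ :\ 0\leq s_i<1\Bigr\}.
\]
Since $\Omega$ is convex and contains $0$, we have $\Pi\subset eQm\,\Omega$. Let $S$ be the intersection of $\nu(B_L(\eta))$ with a coset of $\Lambda'$. For $a\in S$, we have $a+\Pi\subset2L\,\Omega$.

The set $\Pi$ is a fundamental domain for a sublattice of $\Lambda'$ of index $\vol(\Pi)/[\Lambda:\Lambda']$. A point of $\Lambda\otimes\R$ therefore lies in at most that many of the sets $a+\Pi$ with $a\in S$. Integrating, we get
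\[
\#S\cdot\vol(\Pi)\leq\vol(2L\,\Omega)\cdot\frac{\vol(\Pi)}{[\Lambda:\Lambda']},
\]
and the lemma follows from Proposition \ref{prop okounkov}.
\end{proof}

\section{A $p$-adic estimate for interpolation determinants}

In this section, $V\subset X_C$ is irreducible of dimension $e\geq1$. We fix $n\geq1$ and put $Q=p^n$ and $W=f^n(V)$. The linear forms $\ell_i$ are those attached to $W$.

\subsection{Forms with bounded denominators}

The following lemma is the only place where inseparability is used.

\begin{lemm}\label{lemm rank}
Let $\eta\in\Sigma(W)$, let $\xi$ be an extension of $\eta$ to $C(V)$, and let $T\geq1$ be an integer. Consider the forms $P$ of degree $L$ such that
\[
\|P\|<|\pi|^{-T}\quad\text{and}\quad\|P\|_W\leq1.
\]
The residues of the functions $P/\ell_0^L$ span a $\cK_\xi^Q$-subspace of $\cK_\xi$ of dimension at most $T^N$.
\end{lemm}
\begin{proof}
By Lemma \ref{lemm pullback}, $\xi$ is a Gauss point of $V$, and we use the notation of Lemma \ref{lemm subfield}. We have $|X_i/\ell_0|_\eta\leq1$ for all $i$ by Lemma \ref{lemm gauss}(1). Equality holds for some $i$ because $\ell_0$ has integral coefficients, say for $i=0$. Multiplying all the residues by one nonzero element does not change the dimension of their span, so we may work with $P/X_0^L$.

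The generic point of $V$ extends to a point $x\in\cX(\cO)$, and $f^n(x)=[1:y_1:\cdots:y_N]$ with $y_i=X_i/X_0\in\cO$. The absolute Frobenius commutes with all morphisms, so $f^n$ is equal to $\Frob^n\circ g^n$ on the special fibre of $\cX$. Hence each $y_i$ is a $Q$-th power in $\cO/\pi\cO$. As $\pi$ divides $p$, Lemma \ref{lemm subfield} allows us to write
\[
y=b+\pi z,\qquad b\in\cO_0^N,\quad z\in\cO^N.
\]
Expanding at $b$, we get
\[
P/X_0^L=P(1,y)=\sum_{a\in\N^N}P_a(b)\,\pi^{|a|}z^a,
\]
where $P_a(b)\in\cH_0$ and $|P_a(b)|\leq\|P\|$. The terms with $|a|\geq T$ have absolute value less than $1$. Thus $P/X_0^L$ has the same residue as an integral element of the $\cH_0$-vector space spanned by the $z^a$ with $|a|<T$.

This space does not depend on $P$ and has dimension at most $T^N$. Integral elements whose residues are linearly independent over $\cK_\xi^Q$ are linearly independent over $\cH_0$, and the lemma follows.
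\end{proof}

\subsection{The determinant}

We now measure how far the residue fields of $W$ are from consisting of $Q$-th powers.

\begin{defi}\label{defi admissible}
Let $I>0$ and $m\geq1$. The pair $(V,n)$ is \emph{$(I,m)$-admissible} if every $\eta\in\Sigma(W)$ has an extension $\xi$ to $C(V)$ for which there is a valuation $\nu$ of maximal rank of $\cK_\xi$, with value group $\Lambda_\xi$, such that:
\begin{enumerate}
\item the image of $\nu(\cK_\eta^\times)$ in $\Lambda_\xi/Q\Lambda_\xi$ has order at least $I$;
\item $\nu(B_m(\eta))$ spans $\Lambda_\xi\otimes\R$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop local}
Assume that $(V,n)$ is $(I,m)$-admissible and that $W$ is cut out by forms of degree at most $\delta'$. Let $L$ and $T$ be positive integers such that
\[
L\geq\max(2N\delta',eQm)\quad\text{and}\quad I\geq2\cdot4^eT^N,
\]
and put $H=H_W(L)$. Then for all forms $P_1,\ldots,P_H$ of degree $L$ over $\cO_C$ and all points $y_1,\ldots,y_H$ of the cone over $W(C)$, we have
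\[
\bigl|\det(P_i(y_l))_{i,l}\bigr|\leq|\pi|^{TH/2}\prod_{l=1}^H\|y_l\|^L.
\]
\end{prop}
\begin{proof}
We may assume that the $P_i$ are linearly independent on $W$. Their matrix in an orthonormal basis for $\|\cdot\|_W$ has entries in $\cO_C$, and we put it in Smith normal form. After transforming the $P_i$ by an element of $\mathrm{GL}_H(\cO_C)$, we can thus assume that $P_i=\lambda_iE_i$, where $0<|\lambda_i|\leq1$ and the forms $E_i$ are orthonormal for $\|\cdot\|_W$. The determinant is then bounded by $\prod_i|\lambda_i|\cdot\prod_l\|y_l\|^L$. It is enough to show that the set
\[
J=\{i\ :\ |\lambda_i|>|\pi|^T\}
\]
has at most $H/2$ elements.

For $\eta\in\Sigma(W)$, let $U_\eta\subset B_L(\eta)$ be the $k$-span of the residues of the $E_i/\ell_0^L$ with $i\in J$. By orthonormality and Lemma \ref{lemm gauss}(1), these residues are linearly independent in $\prod_\eta\cK_\eta$. Hence
\[
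\#J\leq\sum_\eta\dim_kU_\eta.
\]

Fix $\eta$, and take $\xi$ and $\nu$ as in Definition \ref{defi admissible}. For $i\in J$ we have $\|E_i\|\leq|\lambda_i|^{-1}<|\pi|^{-T}$. By Lemma \ref{lemm rank}, the $\cK_\xi^Q$-span of $U_\eta$ has dimension at most $T^N$. Elements of $\cK_\xi$ whose values are distinct modulo $Q\Lambda_\xi$ are linearly independent over $\cK_\xi^Q$. Therefore $\nu(U_\eta)$ meets at most $T^N$ classes modulo $Q\Lambda_\xi$.

Put $\Lambda=\nu(\cK_\eta^\times)$ and $\Lambda'=\Lambda\cap Q\Lambda_\xi$. Then $\Lambda'$ contains $Q\Lambda$ and has index at least $I$ in $\Lambda$, and $\nu(U_\eta)$ lies in at most $T^N$ cosets of $\Lambda'$. By \eqref{eq leaves} and Lemma \ref{lemm cosets},
\[
\dim_kU_\eta\leq T^N\,\frac{\Delta_\eta(2L)^e}{e!\,I}.
\]
We sum over $\eta$, and use \eqref{eq sum} and Proposition \ref{prop hilbert}:
\[
\#J\leq\frac{4^eT^N}{I}\cdot\deg W\cdot\frac{(L/2)^e}{e!}\leq\frac H2.\qedhere
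\]
\end{proof}

\section{Lower bounds for the canonical height}

We return to subvarieties of $X_{\Kbar}$. If $\sigma:\Kbar\to C$ is a $K$-embedding, we write $V^\sigma\subset X_C$ for the base change of $V$.

\subsection{The product formula}

\begin{prop}\label{prop global}
There exists $c_1\geq2$ with the following property. Let $V$ be a subvariety of dimension $e\geq1$, cut out by forms of degree at most $\delta$, with $\delta\geq2$. Let $n,m\geq1$. Assume that $(V^\sigma,n)$ is $(I,m)$-admissible for every $\sigma$, and that
\[
I\geq c_1\bigl(n+\log(m\delta)\bigr)^N.
\]
Put $M=c_1^nm\delta$. Then there is a form of degree at most $M$ which does not vanish identically on $V$ and which vanishes at all the points of $V$ of height $\hh\leq1/M$.
\end{prop}
\begin{proof}
Let $W=V_n$, and let $L=L_j$ be the first term of the sequence of Lemma \ref{lemm adapted} which is at least $\max(2N\delta_n,ep^nm)$, with $\delta_n$ as in Lemma \ref{lemm equations}. We have $L\geq2$ and $d^nL\leq c_2^nm\delta$. Put $H=H_W(L)$ and
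\[
\beta=-\frac{[K_v:\Q_p]}{[K:\Q]}\log|\pi|>0.
\]
Since $H\leq(L+1)^N$ and $2^{j-1}\leq L$, there is a constant $c_3$ such that the integer $T=\lceil c_3\log L\rceil$ satisfies
\begin{equation}\label{eq T}
\beta T/2>\log H+1+rjc_0.
\end{equation}
As $T\leq c_4(n+\log(m\delta))$, we can choose $c_1\geq c_2$ so that the hypothesis on $I$ implies $I\geq2\cdot4^eT^N$.

We claim that some form $P$ of degree $L$, not identically zero on $W$, vanishes at all the points of $W$ of height $\hh\leq1/L$. By \eqref{eq height}, the form $P\circ F^n$ then has the required properties.

Suppose that there is no such $P$. By Lemma \ref{lemm adapted}, there are adapted forms $P_1,\ldots,P_H$ which give a basis of the forms of degree $L$ on $W$. By our assumption, there are points $y_1,\ldots,y_H$ of $W$ with $\hh(y_l)\leq1/L$ such that, after a choice of coordinates,
\[
D=\det(P_i(y_l))_{i,l}\neq0.
\]
Let $K'\subset\Kbar$ be a finite extension of $K$ containing these coordinates. For each place $w$ of $K'$, put
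\[
\Theta_w=\prod_{l=1}^H\prod_{i=0}^{j-1}\|F^i(y_l)\|_w^r.
\]
The definition of adapted forms gives $|D|_w\leq\Theta_w$ if $w$ is finite, and $|D|_w\leq H^H\Theta_w$ if $w$ is infinite.

A place $w$ above $v$ is induced by some embedding $\sigma$. By \eqref{eq good}, we then have $\Theta_w=\prod_l\|y_l\|_w^L$, and Proposition \ref{prop local} applied to $V^\sigma$ gives
\[
|D|_w\leq|\pi|^{TH/2}\,\Theta_w.
\]
The product formula for $D$ now yields
\[
\frac{\beta TH}{2}\leq H\log H+r\sum_{l=1}^H\sum_{i=0}^{j-1}h(f^i(y_l)).
\]
By \eqref{eq height}, we have $r\sum_{i<j}h(f^i(y_l))\leq L\,\hh(y_l)+rjc_0\leq1+rjc_0$ for each $l$. This contradicts \eqref{eq T}.
\end{proof}

\subsection{Uniform bounds}

Let $D_n(V)$ be the degree of the map $f^n:V\to V_n$. Theorems \ref{theo uniform} and \ref{theo sharp} both follow from the next statement.

\begin{theo}\label{theo degree}
There exists $c\geq2$ with the following property. Let $V$ be a subvariety of dimension $e\geq1$, cut out by forms of degree at most $\delta$, with $\delta\geq2$. Let $n\geq1$ be such that
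\begin{equation}\label{eq degree}
p^{en}\geq c\,(n+\log\delta)^N\,D_n(V).
\end{equation}
Then the points of $V$ of height $\hh\leq1/(c^n\delta)$ lie on a hypersurface of degree at most $c^n\delta$ which does not contain $V$.
\end{theo}
\begin{proof}
Put $Q=p^n$. By Proposition \ref{prop global}, it suffices to show that $(V^\sigma,n)$ is $(Q^e/D_n(V),1)$-admissible for every $\sigma$.

Let $\eta\in\Sigma(V_n^\sigma)$, and let $\xi$ be any extension of $\eta$ to $C(V^\sigma)$. Take the lexicographic monomial valuation of $k(\bar u_1,\ldots,\bar u_e)\subset\cK_\eta$, and extend it to a valuation $\nu$ of $\cK_\xi$. The $\bar u_i$ lie in $B_1(\eta)$ and have linearly independent values, so condition (2) of Definition \ref{defi admissible} holds with $m=1$. Moreover,
\[
[\Lambda_\xi:\nu(\cK_\eta^\times)]\leq[\cK_\xi:\cK_\eta]\leq D_n(V).
\]
Since $\Lambda_\xi/Q\Lambda_\xi$ has order $Q^e$, condition (1) follows.
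\end{proof}

\begin{proof}[Proof of Theorem \ref{theo sharp}]
Here $D_n(V)=1$, so \eqref{eq degree} holds for some $n\leq c_5(1+\log\log\delta)$. As $\log\delta\geq\log3>1$, we have $c^n\leq(\log\delta)^\kappa$ for a suitable $\kappa$, and Theorem \ref{theo degree} gives the hypersurface. The statement about curves follows from B\'ezout's theorem.
\end{proof}

Note that birationality is only used for one value of $n$, of size $O(\log\log\delta)$.

\begin{lemm}\label{lemm general type}
There exists $c_6$ such that, if $V$ has dimension $e\geq1$ and $V_n$ is of general type, then $D_n(V)\leq c_6(\deg V)^{e+1}$.
\end{lemm}
\begin{proof}
Write $\vol(Y)$ for the volume of the canonical bundle of a desingularization of $Y$. By the ramification formula, $\vol(V)\geq D_n(V)\vol(V_n)$. By the theorem of Hacon--McKernan, Takayama and Tsuji (see \cite{HM06,Tak06}), the volume of a variety of general type of dimension $e$ in characteristic $0$ is at least a positive constant depending only on $e$.

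It remains to check that $\vol(V)\leq\Delta^{e+1}$, where $\Delta=\deg V$. A general linear projection is a finite birational map from $V$ to a hypersurface of degree $\Delta$ in $\PP^{e+1}$. By adjunction, the canonical divisor of the normalization $\widetilde V$ is $\Delta-e-2$ times the hyperplane class minus an effective divisor. The $s$-canonical forms on a desingularization therefore embed in $H^0(\widetilde V,\cO(s\Delta))$, whose dimension is asymptotic to $\Delta^{e+1}s^e/e!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo uniform}]
For $\delta\geq2$, put $n(\delta)=\lceil c_7\log\delta\rceil$, where $c_7$ is large enough that
\[
p^{n(\delta)}\geq c\,(n(\delta)+\log\delta)^N\,c_6\,\delta^{N+1}\qquad\text{for all }\delta\geq2.
\]
Let $Y$ be a subvariety of positive dimension and of degree at most $\delta$, such that $f^{n(\delta)}(Y)$ is of general type. By Lemma \ref{lemm general type} and Theorem \ref{theo degree}, the points of $Y$ of height at most $\delta^{-c_8}$ lie on a hypersurface of degree at most $\delta^{c_8}$ which does not contain $Y$.

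Now consider a finite family of subvarieties of total degree at most $\delta$. Replace each member $Y$ of the above kind by the components of its intersection with that hypersurface, and keep the other members. By B\'ezout's theorem, the new family has total degree at most $\delta^{1+c_8}$. It contains all the points of height at most $\delta^{-c_8}$ of the old family.

We start from the family $\{V\}$ and carry out this step $\dim X$ times, replacing $\delta$ by $\delta^{1+c_8}$ each time. A member which is kept is a point or has an iterate which is not of general type, and we leave it unchanged at all later steps. The dimension of the other members drops at each step. The final family thus has the required properties, for $\kappa$ large enough in terms of $c_7$, $c_8$ and $\dim X$.
\end{proof}

\subsection{Exact subvarieties}

A subvariety which is not exact may have very large degrees $D_n(V)$, so that Theorem \ref{theo degree} does not apply to it. We go back to Proposition \ref{prop global} and choose the valuations differently.

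\begin{proof}[Proof of Theorem \ref{theo exact}]
Assume that $V$ is not exact. Then $e=\dim V\geq1$, and there is a nonconstant function $z$ which lies in $\Kbar(V_n)$ for every $n$. We show that $\mu(V)>0$. In this proof, the constants $b_1,b_2,b_3$ may depend on $V$ and $z$, but not on $n$.

As $V$ and $z$ are defined over a number field, there are only finitely many pairs $(V^\sigma,z^\sigma)$. For each of them and each $\xi\in\Sigma(V^\sigma)$, fix a valuation $\nu$ of maximal rank of $\cK_\xi$, and identify its value group $\Lambda_\xi$ with $\Z^e$.

The field $C(V^\sigma)$ has transcendence degree $e-1$ over $C(z^\sigma)$. By Abhyankar's inequality, the residue field of $C(z^\sigma)$ at $\xi$ is therefore strictly larger than $k$. Since the residue field of $\nu$ is $k$, we can subtract a constant if necessary and find a nonzero element $a$ of the residue field of $C(z^\sigma)$ with $\nu(a)\neq0$. We fix such an $a$.

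Now let $n\geq1$ and $\eta\in\Sigma(V_n^\sigma)$, and let $\xi$ extend $\eta$. By Lemma \ref{lemm pullback}, $\xi$ is one of the finitely many Gauss points considered above. We check the two conditions of Definition \ref{defi admissible} for the valuation $\nu$ attached to it.

Since $z^\sigma\in C(V_n^\sigma)$, we have $a\in\cK_\eta$. The order of $\nu(a)$ in $\Z^e/p^n\Z^e$ is at least $p^n/b_1$, so condition (1) holds with $I=p^n/b_1$.

For condition (2), choose coordinates $\bar x_i\in B_1(\xi)$ for the reduction of the generic point of $V^\sigma$. The elements $\bar u_i\in B_1(\eta)$ attached to $V_n^\sigma$ are
\[
\bar u_i=\bar\ell_i(\bar F^n(\bar x))/\bar\ell_0(\bar F^n(\bar x)).
\]
Let $U\subset B_m(\eta)$ be the space of polynomials of degree at most $m$ in the $\bar u_i$. Then $\bar\ell_0(\bar F^n(\bar x))^mU\subset B_{md^n}(\xi)$. The Okounkov body of $(\xi,\nu)$ is compact by Proposition \ref{prop okounkov}, so $\nu(U)$ lies in a cube of side $b_2md^n$. A hyperplane contains at most $(b_2md^n+1)^{e-1}$ lattice points of this cube, whereas
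\[
\#\nu(U)=\binom{m+e}{e}>\frac{m^e}{e!}.
\]
For $m=\lceil b_3d^{en}\rceil$ with $b_3$ large enough, $\nu(U)$ therefore lies in no hyperplane, which is condition (2).

Let $V$ be cut out by forms of degree at most $\delta$, with $\delta\geq2$. Then $n+\log(m\delta)=O(n)$, while $I=p^n/b_1$. Proposition \ref{prop global} thus applies for $n$ large enough, and gives $\mu(V)\geq1/(c_1^nm\delta)>0$.
\end{proof}

\section{Examples and limits of the results}

\subsection{Abelian varieties}

Let $X$ be an abelian variety with a symmetric ample line bundle, let $v$ be any place of good reduction, and let $f=[p]$. On the special fibre, $[p]$ is the composite of the relative Frobenius and the Verschiebung. As the residue field is perfect, $f$ has inseparable reduction.

\begin{prop}\label{prop abelian}
A subvariety $V$ is exact for $[p]$ if and only if it is a translate of an abelian subvariety.
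\end{prop}
\begin{proof}
Let $G$ be the stabilizer of $V$. Since $[p^n]$ is a Galois covering, $\Kbar(V_n)$ is the subfield of $\Kbar(V)$ fixed by $G[p^n]$. It contains $\Kbar(V/G)$, so if $V$ is exact then $V$ is a single coset of $G$. Conversely, if $V$ is a translate of an abelian subvariety $G$, then $G[p^\infty]$ is dense in $G$ and fixes only the constants.
\end{proof}

If a translate $x+G$ has essential minimum $0$, then the image of $x$ in $X/G$ has height $0$ and is torsion. Theorem \ref{theo exact} thus specializes to the theorem of Ullmo and Zhang.

Theorem \ref{theo sharp} applies to every $V$ of positive dimension whose stabilizer has no point of order $p$. It needs no assumption on ordinary primes or on the codimension. On the other hand, the bounds of \cite{Gal10a,Gal10b} are expressed in terms of an obstruction degree, which can be smaller than our $\delta$.

\subsection{Sharpness}

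Let $f$ be the $p$-th power map of $\PP^2$, for which $\hh=h$. Let $\delta\geq 3$ be prime to $p$, and let $V$ be the curve $x^\delta+y^\delta=1$. No nontrivial element of $\mu_{p^\infty}^2$ stabilizes $V$, so all the iterates of $f$ are birational on $V$. The essential minimum of $V$ is that of the line $x+y=1$ divided by $\delta$. Moreover, $V$ contains the $2\delta^2$ torsion points for which $x^\delta$ and $y^\delta$ are the two primitive sixth roots of unity. The powers of $\delta$ in Theorem \ref{theo sharp} are therefore optimal.

The next two examples are of the type found in \cite{GTZ11}. Let $E$ be an elliptic curve with complex multiplication by $\Z[i]$, and let $V$ be the diagonal of $E\times E$. Its torsion points are dense, so $\mu(V)=0$ for both maps below.

First take $f=(2+i,2-i)$. Since $2+i$ and $2-i$ are coprime, every $f^n$ restricts to an embedding of $V$, and $V$ is not exact. Theorems \ref{theo exact} and \ref{theo sharp} thus fail for some polarized endomorphisms without inseparable reduction.

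Now take $f=(p(2+i),p(2-i))$, where $p$ lies below a place of good reduction of $E$. This map has inseparable reduction, and $V$ is exact. It is not preperiodic, because $(2+i)/(2-i)$ is not a root of unity. The conclusion of Theorem \ref{theo exact} therefore cannot be strengthened to preperiodicity. We do not know the answer to the following question.

\begin{question}
Assume that $f$ has inseparable reduction. Does every subvariety with $\mu(V)=0$ contain a Zariski dense set of preperiodic points?
\end{question}

\end{document}
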